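# The BCZ map has minimal self-joinings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Boca–Cobeli–Zaharescu map T generates the Farey sequences and is a first-return map of the horocycle flow on the space of lattices. We classify all joinings of any finite family of positive powers of T. In particular, T has minimal self-joinings of all orders, and distinct positive powers of T are disjoint. We deduce that T is mixing of all orders, has no nontrivial factors, commutes only with its powers, and is Möbius disjoint at every point.

## 1. Introduction

Let $\Omega=\{(a,b)\in(0,1]^2:a+b>1\}$ and $dm=2\,da\,db$. The BCZ map [BCZ] is the $m$-preserving bijection
$$T(a,b)=\Big(b,\ \Big\lfloor\frac{1+a}{b}\Big\rfloor b-a\Big).$$
List the Farey fractions of order $Q$ in $[0,1]$ in increasing order. Let $q_0,\dots,q_{N_Q}$ be their denominators, extended periodically. Then $T^n(1/Q,1)=(q_n/Q,q_{n+1}/Q)$. Thus $T$ generates the gaps between the tangencies of the Ford circles with the real line.

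### Previous results

Athreya and Cheung [AC] identified $T$ as a return map of the horocycle flow, proved that it is ergodic with zero entropy, and asked whether it is mixing. Cheung and Quas [CQ] proved weak mixing, and Artiles [Ar] extended this to lattice surfaces. The strongest result so far is the 2026 theorem of Artiles, Best and Bordignon [ABB] that $T$ is (2-fold) mixing.

Much more is known for the flow. Ratner classified the joinings of horocycle flows [R1] and of their smooth time changes [R2]. Möbius disjointness is known for horocycle flows [BSZ] and for nontrivial smooth time changes on compact quotients [FF, KLU]. These theorems do not apply to $T$, whose time variable counts visits to a cross-section with boundary. To my knowledge, the joinings, factors and centralizer of $T$ were unknown, as were the BCZ cases of Rokhlin's multiple mixing problem and of Sarnak's Möbius disjointness problem.

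### New results

A *joining* of $T^{p_1},\dots,T^{p_d}$ is a probability measure on $\Omega^d$ that is invariant under $T^{p_1}\times\dots\times T^{p_d}$ and has all marginals equal to $m$.

**Theorem A.** *Let $p_1,\dots,p_d$ be positive integers and let $\lambda$ be an ergodic joining of $T^{p_1},\dots,T^{p_d}$. Then $\{1,\dots,d\}$ can be partitioned into blocks so that:*

1. *the blocks of coordinates are mutually independent under $\lambda$;*
2. *if $i,l$ lie in one block, then $p_i=p_l$ and there is an integer $k$ with $x_l=T^kx_i$ almost surely.*

The case $p_1=\dots=p_d=1$ says that $T$ has minimal self-joinings of all orders, a property introduced by Rudolph [Ru]. The horocycle flow on the space of lattices has infinitely many additional self-joinings, coming from Hecke correspondences. So its return map is more rigid than the flow itself.

**Corollary B.** *The map $T$ is mixing of all orders. Its only factors are itself and the one-point system. Every measure-preserving map commuting with $T$ is a power of $T$. In particular, $T$ has no roots and does not embed in a flow.*

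**Corollary C.** *Either fix $x=(a,b)\in\Omega$ with $b/a$ irrational and let $N\to\infty$, or take $x=(1/Q,1)$, $N=N_Q$ and let $Q\to\infty$. Then, for $f,f_1,\dots,f_d\in C(\overline\Omega)$ and integers $0<p_1<\dots<p_d$,*
$$\frac{p_d}{N}\sum_{n\le N/p_d}\prod_{i=1}^d f_i(T^{p_in}x)\to\prod_{i=1}^d\int f_i\,dm,
\qquad \frac1N\sum_{n\le N}\mu(n)f(T^nx)\to0,$$
*where $\mu$ is the Möbius function. The second limit holds for every fixed $x\in\Omega$.*

For example, the $n$th and $2n$th Farey gaps are asymptotically independent, and $\sum_{n\le N_Q}\mu(n)q_n=o(Q^3)$.

### The idea

Our argument has a parallel in the work of Rudnick and Zhang [RZ], who study tangencies in circle packings by writing curvature as the square of a linear form, so that a curvature cutoff becomes a strip in the plane. They prove that gap statistics are conformally invariant by showing that, locally, a Möbius map changes the ordered list of tangencies only by inserting or deleting circles whose curvature is close to the cutoff.

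For them these insertions and deletions are an error term. Here similar ones drive the proof. Two nearby orbits of $T$ are the tangency lists of two nearby Möbius images of the Ford packing, and each insertion or deletion shifts one list against the other by one step. We call this a *slip*. Slips caused by dilations also underlie [CQ] and [ABB].

If one coordinate of a joining slips alone, Ratner's shearing argument makes it independent of the others. If two coordinates always slip together, we reconstruct their renormalized lattices from the slip times and deduce that they lie on the same orbit.

## 2. Background

Write a vector as $v=(\xi(v),\eta(v))$. Let $X$ be the space of unimodular lattices in $\mathbb R^2$, with Haar probability measure $m_X$. Put $\tau=\pi^2/3$ and, for $x=(a,b)$,
$$h_s=\begin{pmatrix}1&0\\-s&1\end{pmatrix},\quad D_L=\begin{pmatrix}L&0\\0&1/L\end{pmatrix},\quad g_x=\begin{pmatrix}a&b\\0&1/a\end{pmatrix},\quad \Lambda_x=g_x\mathbb Z^2.$$
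Theorem A uses the following known facts.

**(F1)** [AC] The map $x\mapsto\Lambda_x$ is injective. List the primitive vectors of $\Lambda_x$ with $0<\xi\le1$ by increasing slope as $v_n=v_n(x)$, $n\in\mathbb Z$, with $v_0=(a,0)$. Let $R_n(x)$ be the slope of $v_n$. Then
$$T^nx=(\xi(v_n),\xi(v_{n+1})),\qquad \Lambda_{T^nx}=h_{R_n(x)}\Lambda_x.$$
The $R_n$ are the Birkhoff sums of $R(a,b)=1/(ab)\ge1$, and $\int R\,dm=\tau$.

In the language of [RZ], a primitive vector is the circle of curvature $2\xi^2$ tangent to the real line at $\eta/\xi$.

**(F2)** [AC] For Borel $F\ge0$,
$$\tau\int F\,dm_X=\int_\Omega\int_0^{R(x)}F(h_s\Lambda_x)\,ds\,dm(x).$$

**(F3)** [CQ] The map $T$ is weakly mixing, so all its nonzero powers are ergodic. Consequently almost every ergodic component of a joining is a joining.

**(F4)** (Siegel's mean value theorem.) The $m_X$-average number of nonzero lattice points in a Borel set $E$ is its area $|E|$.

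Let $\operatorname{sys}\Lambda$ be the length of a shortest nonzero vector. If $\operatorname{sys}\Lambda\ge r$, with $0<r\le1$, then a reduced basis of $\Lambda$ has vectors of length at most $2/r$. Tiling by its parallelogram gives
$$\#(\Lambda\cap E)=|E|+O(W/r+r^{-2})\tag{1}$$
for every convex set $E$ of diameter at most $W$, wherever it is located.

We magnify the cutoff line $\xi=1$ by setting
$$\Lambda_x^L=D_L\Lambda_x,\qquad Z_x^L=\{v-(L,0):v\in\Lambda_x^L\text{ primitive}\}.$$
All rectangles below are compact, axis-parallel and of positive area.

## 3. Three lemmas

**Lemma 1.** *Let $x$ have law $m$.*

*(a) For $L\ge1$, the probability that $\operatorname{sys}\Lambda_x^L<r$ is $O(r^2)$. The laws of $\Lambda_x^L$ are tight, and each weak limit as $L\to\infty$ is at most $\tau m_X$.*

*(b) For a rectangle $B$, for $L\ge L_0(B)$ and for every integer $n\ge1$, the expected number of points of $n\Lambda_x^L$ in $B+(L,0)$ is at most $2\tau|B|/n^2$.*

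*(c) Fix $S\ge1$. If $L\ge L_0(S)$ and $\operatorname{sys}\Lambda_x^L\ge L^{-1/10}$, then*
$$R_n(x)=\tau n+O_S(L^{3/2})\qquad(0\le n\le SL^2).$$

*Proof.* By (F2), the bound $R\ge1$ and the $D_L$-invariance of $m_X$,
$$\int_\Omega\int_0^1F(h_{s/L^2}\Lambda_x^L)\,ds\,dm(x)\le\tau\int F\,dm_X\qquad(F\ge0).$$
The matrices $h_{s/L^2}$ have operator norm at most 2 and tend to the identity. Together with (F4) and Mahler's compactness criterion, this gives (a).

These matrices move points of $B+(L,0)$ by $O_B(1/L)$. So (b) follows by applying (F4) to $n^{-1}(B'+(L,0))$, where $B'$ is a neighbourhood of $B$ of area $2|B|$.

For (c), put $r=L^{-1/10}$ and let $0<s\le\tau S+1$. The number $\mathcal N(s)$ of $n\ge1$ with $R_n(x)\le sL^2$ is the number of primitive points of $\Lambda_x^L$ in the triangle $\{0<\xi\le L,\ 0<\eta\le s\xi\}$. Möbius inversion and (1) give, for a constant $C=C(S)$,
$$\mathcal N(s)=\sum_{k\le CL/r}\mu(k)\Big(\frac{sL^2}{2k^2}+O_S\Big(\frac L{kr}+r^{-2}\Big)\Big)=\frac{sL^2}{\tau}+O_S(L^{3/2}).$$
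For large $L$ we have $\mathcal N(\tau S+1)>SL^2$. We may therefore substitute $s=R_n(x)/L^2$, for which $\mathcal N(s)=n$. ∎

The next lemma says that the primitive points near the cutoff determine the lattice. The reason is that more than half of all lattice points are primitive.

**Lemma 2.** *For each $\kappa>0$ there is $W$ with the following property. Let $B$ be a rectangle of area at least $W^2$. For all sufficiently large $L$, with $m$-probability at least $1-\kappa$, the differences of points of $Z_x^L\cap B$ include a basis of $\Lambda_x^L$.*

*Proof.* Since $D_cZ_x^L=Z_x^{cL}$, we may assume that $B$ is a square of side $W$. By Lemma 1(a), Lemma 1(b) and Markov's inequality, there are $r$ and $P$, depending only on $\kappa$, such that for large $L$ the following both hold with probability at least $1-\kappa$:

- $\operatorname{sys}\Lambda_x^L\ge r$;
- at most $0.01W^2$ points of $B+(L,0)$ lie in $\bigcup_{n>P}n\Lambda_x^L$.

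Take $W$ large in terms of $r$ and $P$. Use (1) to count the points of $\Lambda_x^L$ in $B+(L,0)$, and those of $\ell\Lambda_x^L$ for each prime $\ell\le P$. As $\sum_{\ell\text{ prime}}\ell^{-2}<0.46$, we obtain
$$\#(Z_x^L\cap B)\ge0.52W^2.$$

Let $e$ be either vector of a reduced basis of $\Lambda_x^L$. The sets $Z_x^L\cap B$ and $(Z_x^L\cap B)+e$ both lie in the intersection of $\Lambda_x^L-(L,0)$ with a square of side $W+4/r$. By (1), this intersection has at most $1.01W^2$ points. Hence the two sets meet, and $e$ is a difference. ∎

Give $\Omega$ the metric
$$\rho\big((a,b),(a',b')\big)=\max\big(|a-a'|,\ |b/a-b'/a'|^{1/2}\big),$$
and give $\Omega^d$ the corresponding maximum metric. A joining may be singular, so we need to show that it has many pairs of points at a common small distance.

**Lemma 3.** *Let $\lambda$ be a probability measure on $\Omega^d$ with marginals $m$, and let $G\subset\Omega^d$ be compact with $\lambda(G)>0$. There are Borel sets $E_j\subset G$ with $\limsup_j\lambda(E_j)>0$ such that every $z\in E_j$ has a partner $z'\in G$ satisfying*
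$$2^{-j-1}<\rho(z,z')\le2^{-j}.$$

*Proof.* Let $\phi_j(z)=\lambda\{z'\in G:\rho(z,z')\le2^{-j}\}$, which is positive for almost every $z\in G$. Put $E_j=\{z\in G:\phi_j(z)>\phi_{j+1}(z)\}$. Points of $E_j$ have the required partners.

If a Borel set $A\subset G$ has diameter at most $2^{-j}$, then $\phi_j\ge\lambda(A)$ on $A$, so $\int_A\phi_j^{-1}d\lambda\le1$. In particular $\int_G\phi_0^{-1}d\lambda<\infty$. A ball of radius $2^{-j}$ is covered by $32^d$ sets of diameter at most $2^{-j-1}$. So by Fubini's theorem,
$$\int_G\frac{\phi_j}{\phi_{j+1}}\,d\lambda=\int_G\int_{\{z\in G:\,\rho(z,z')\le2^{-j}\}}\frac{d\lambda(z)}{\phi_{j+1}(z)}\,d\lambda(z')\le32^d.$$
Using $\log t\le\sqrt t$ and Cauchy–Schwarz, we get
$$\int_G\log\frac{\phi_0}{\phi_N}\,d\lambda=\sum_{j<N}\int_{E_j}\log\frac{\phi_j}{\phi_{j+1}}\,d\lambda\le\sum_{j<N}\big(32^d\lambda(E_j)\big)^{1/2}.$$
Under $m$ the coordinate $a$ has density at most 2, so $\phi_N\le4\cdot2^{-N}$. The left side is therefore at least $N\lambda(G)\log2-O(1)$. Hence $\lambda(E_j)$ does not tend to zero. ∎

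## 4. Slips

Say that coordinate $i$ of a joining $\lambda$ is *free* if $\lambda$ is invariant under $T$ applied to that coordinate alone. By the mean ergodic theorem, a free coordinate is independent of the tuple of all the others.

**Proposition 4.** *Let $\lambda$ be an ergodic joining of $T^{p_1},\dots,T^{p_d}$ with no free coordinate. There are integers $L_j\to\infty$ along which the law of $(\Lambda_{x_1}^{L_j},\dots,\Lambda_{x_d}^{L_j})$ converges to a probability measure $\nu$ on $X^d$ with the following property. For a set of tuples $(\Lambda_1,\dots,\Lambda_d)$ that is not $\nu$-null, there are sets $J_1,\dots,J_d\subset(0,\infty)$ such that:*

1. *$J_i-J_i\subset p_i^{-1}\eta(\Lambda_i)$, and $J_i-J_i$ generates this group if $J_i$ is infinite;*
2. *at least one $J_i$ is infinite;*
3. *every point of $\bigcup_iJ_i$ belongs to at least two of the sets.*

*Proof.* **Step 1: a set of generic points.** For $\mathbf k\in\mathbb Z^d$ write $T^{\mathbf k}=T^{k_1}\times\dots\times T^{k_d}$, and put $\mathbf T=T^{(p_1,\dots,p_d)}$. Fix a countable dense set $\mathcal F\subset C(\overline\Omega^d)$. The theorems of Birkhoff and Egorov give a compact $G\subset\Omega^d$ of positive measure such that, for each $f\in\mathcal F$, each $\mathbf k$ and each $i$,
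$$\frac1N\sum_{n<N}f(T^{\mathbf k}\mathbf T^nz)\to\int f\circ T^{\mathbf k}\,d\lambda,\qquad \frac{R_N(x_i)}N\to\tau,\tag{2}$$
uniformly in $z=(x_1,\dots,x_d)\in G$.

By Lemma 3, after relabelling, there are integers $L_j\to\infty$ and sets $E_j\subset G$ with $\lambda(E_j)\ge c>0$ whose points have partners in $G$ at distance in $(1/(2L_j),1/L_j]$.

**Step 2: passing to a limit.** The closed subsets of $\mathbb R^2$ form a compact metrizable space in the Chabauty–Fell topology. By Lemma 1(a), the laws of $\big(z,(\Lambda_{x_i}^{L_j},Z_{x_i}^{L_j})_{i\le d}\big)$ under $\lambda$ are tight. Pass to a convergent subsequence and apply Skorokhod's representation theorem. We obtain random points $z^{(j)}$ of law $\lambda$, on one probability space, whose associated lattices and point sets converge almost surely:
$$(\Lambda_i^{(j)},Z_i^{(j)})\to(\Lambda_i,Z_i).$$
Let $\nu$ be the law of $(\Lambda_i)_{i\le d}$. We have $Z_i-Z_i\subset\Lambda_i$, and almost surely, for each $i$:

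**(P1)** $\Lambda_i$ has no nonzero horizontal or vertical vector.

**(P2)** For every half-strip $I\times[t_0,\infty)$, with $I$ an interval of positive length, the differences of the points of $Z_i$ in that half-strip generate $\Lambda_i$.

Property (P1) follows from Lemma 1(a). For (P2) it suffices to treat the countably many half-strips with rational data. Given one of them and $\kappa>0$, choose inside it a rectangle $B$ as in Lemma 2. With probability at least $1-\kappa$, the conclusion of that lemma holds for infinitely many $j$. In that event, compactness gives two differences of points of $Z_i\cap B$ with determinant $\pm1$, and these form a basis of $\Lambda_i$. Let $\kappa\to0$.

With probability at least $c$, we have $z^{(j)}\in E_j$ for infinitely many $j$. Fix any such outcome for which the convergence, (P1) and (P2) hold. Pass to those $j$ and choose partners $z'^{(j)}\in G$. The rest of the proof is deterministic, and we pass to further subsequences freely.

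Since the lattices converge, the sets $Z_i^{(j)}$ are uniformly separated. Each $w\in Z_i$ is thus the limit of points $w^{(j)}\in Z_i^{(j)}$, which are unique for large $j$. In any bounded region, finitely many such sequences eventually account for all points of $Z_i^{(j)}$.

**Step 3: comparing two tangency lists.** Fix a coordinate and drop the index $i$. Write $L=L_j$, and let $x=(a,b)$ and $x'=(a',b')$ be this coordinate of $z^{(j)}$ and $z'^{(j)}$. The matrix $g=g_{x'}g_x^{-1}$ is upper triangular with positive diagonal, and
$$\xi'(v):=\xi(gv)=\Big(1+\frac{\alpha_j}L\Big)\xi(v)+\frac{\beta_j}{L^2}\,\eta(v),$$
where
$$\alpha_j=L\,\frac{a'-a}{a},\qquad \beta_j=L^2aa'\Big(\frac{b'}{a'}-\frac ba\Big).$$
As $G$ is compact, $a$ and $a'$ are bounded away from zero. By the upper bound on the distance between partners, we may assume $(\alpha_j,\beta_j)\to(\alpha,\beta)$. By the lower bound, $(\alpha,\beta)\ne(0,0)$ in at least one coordinate.

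For primitive $v\in\Lambda_x$, put
$$\sigma(v)=\mathbf 1_{\xi(v)\le1}-\mathbf 1_{\xi'(v)\le1}\quad\text{if }\eta(v)>0,$$
and $\sigma(v)=0$ otherwise. Call $v$ a *slip* if $\sigma(v)\ne0$. Identify $v$ with the point $(u,t)=(L(\xi-1),\eta/L)$ of $Z_x^L$. Then, for $t>0$,
$$\sigma=\mathbf 1_{u\le0}-\mathbf 1_{(1+\alpha_j/L)u+\alpha_j+\beta_jt\le0}.\tag{3}$$
By a diagonal argument we may assume that, for each $w\in Z$, the value $\sigma(w^{(j)})$ is eventually constant. Denote it by $\sigma(w)$, and call $w$ a *limit slip* if $\sigma(w)\ne0$.

By (3), every limit slip $(u,t)$ has $t\ge0$ and has $u$ between $0$ and $-\alpha-\beta t$, endpoints allowed. Every point of $Z$ with $t>0$ and $u$ strictly between these values is a limit slip. Define
$$k(s)=\sum_{w=(u,t)\in Z,\ t<s}\sigma(w)\qquad(s>0).$$
Only finitely many terms are nonzero. By (P1), distinct points of $Z$ have distinct heights $t$. So $k$ jumps by $\pm1$ at the height of each limit slip with $t>0$, and is locally constant elsewhere.

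*Claim.* Suppose $[s_1,s_2]\subset(0,\infty)$ contains the height of no limit slip, and let $k=k(s_1)$. Then, for large $j$,
$$T^nx'=T^{n+k}x+O(1/L)\quad\text{uniformly for }\tau n/L\in[s_1,s_2].\tag{4}$$

To prove this, put $v_n=v_n(x)$ and $v_n'=g^{-1}v_n(x')$ for $n\ge1$. The map $g$ preserves orientation and the upper half-plane. So these two sequences list, in counterclockwise order, the primitive vectors of $\Lambda_x$ with $\eta>0$ that satisfy $0<\xi\le1$ and $0<\xi'\le1$ respectively.

In the sector $\mathcal S=\{0<\eta\le(s_2+1)L\xi\}$ we have $\xi'/\xi=1+O(1/L)$. In particular $\xi$ and $\xi'$ are both positive there, so within $\mathcal S$ the two lists differ exactly at the slips. A slip in $\mathcal S$ has $\xi=1+O(1/L)$. Hence its coordinates $(u,t)$ are bounded and its slope is $Lt+O(1)$. Conversely, (3) shows that for large $j$ each slip with $t\le s_2$ lies in $\mathcal S$.

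By (2), the slopes of $v_{n+k}$ and $v_{n+k+1}$ are $\tau n+o(L)$. For large $j$, therefore, neither vector is a slip, and the sum of $\sigma$ over the slips preceding either one is $k$. It follows that $v_n'=v_{n+k}$ and $v_{n+1}'=v_{n+k+1}$. Since $T^nx'=(\xi'(v'_n),\xi'(v'_{n+1}))$ by (F1), this proves (4).

**Step 4: extra invariance.** Restore the index $i$ and put
$$J_i=\{t/p_i:(u,t)\in Z_i\text{ is a limit slip},\ t>0\},\qquad \mathbf k(s)=\big(k_i(p_is)\big)_{i\le d}.$$
Then $J_i-J_i\subset p_i^{-1}\eta(\Lambda_i)$.

If $(\alpha,\beta)=(0,0)$ in coordinate $i$, all its limit slips lie on the line $u=0$, so $\#J_i\le1$ by (P1). Otherwise the region of the upper half-plane strictly between $u=0$ and $u=-\alpha-\beta t$ contains a half-strip. By (P2), $J_i$ is then infinite and its differences generate $p_i^{-1}\eta(\Lambda_i)$. This proves assertions 1 and 2.

Let $0<s_1<s_2$, with $[s_1,s_2]$ disjoint from $\bigcup_iJ_i$. By (4),
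$$\mathbf T^nz'^{(j)}=T^{\mathbf k(s_1)}\mathbf T^nz^{(j)}+O(1/L_j)\qquad(\tau n/L_j\in[s_1,s_2]).$$
Evaluate $f\in\mathcal F$ on both sides, average over these $n$, and let $j\to\infty$. Both starting points lie in $G$, so (2) gives
$$\int f\,d\lambda=\int f\circ T^{\mathbf k(s_1)}\,d\lambda.$$
Thus, away from its jumps, $\mathbf k(s)$ takes values in the group $\{\mathbf k\in\mathbb Z^d:T^{\mathbf k}_*\lambda=\lambda\}$. Its jumps lie in this group too. At a point belonging to $J_i$ alone, the jump would be plus or minus the $i$th unit vector, and coordinate $i$ would be free. This proves assertion 3. ∎

## 5. A coincidence in the limit forces a common orbit

Renormalizing a joining by the geodesic flow is familiar from the study of smooth time changes [R2, AFR]. To return from the limit to the original joining, we use an elementary form of the linearization method of Dani and Margulis.

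**Proposition 5.** *Let $\lambda$ be an ergodic joining of $T^p$ and $T^q$, where $p,q\ge1$. Let $\nu$ be a limit of the laws of $(\Lambda_x^L,\Lambda_y^L)$ along a sequence of integers $L\to\infty$. Suppose that*
$$\nu\{(\Lambda_1,\Lambda_2):p^{-1}\eta(\Lambda_1)=q^{-1}\eta(\Lambda_2)\}>0.$$
*Then $p=q$, and there is an integer $k$ such that $y=T^kx$ almost surely.*

*Proof.* Let $\|g\|$ be the largest absolute value of an entry of a real $2\times2$ matrix $g$.

**Step 1: an estimate at one scale.** Fix $C\ge4$. For an integer $L\ge1$ and $\varepsilon>0$, let $\mathcal E(L,\varepsilon)$ be the set of $(x,y)$ for which some $g$ satisfies
$$g\Lambda_x^L=\Lambda_y^L,\qquad\|g\|\le C,\qquad|g_{12}|\ge1,\qquad|g_{21}|\le\varepsilon.$$
We claim that
$$\lambda(\mathcal E(L,\varepsilon))\ll\theta^{1/6},\qquad\theta=\varepsilon+L^{-1/2}.\tag{5}$$
Implied constants depend only on $C,p,q$. We may assume that $\theta$ is small.

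Put $r=\theta^{1/12}$, so that $r\ge L^{-1/10}$. Outside a set of measure $O(r^2)$, both $\operatorname{sys}\Lambda_x^L$ and $\operatorname{sys}\Lambda_y^L$ are at least $r$. Fix such a pair $(x,y)$.

Suppose that $0\le n<L^2$ and that $(T^{pn}x,T^{qn}y)\in\mathcal E(L,\varepsilon)$, with matrix $g$. Put $s=\tau n/L^2$. By Lemma 1(c),
$$t:=\frac{R_{pn}(x)}{L^2}=ps+O(L^{-1/2}),\qquad t':=\frac{R_{qn}(y)}{L^2}=qs+O(L^{-1/2}).$$
By (F1), the matrix $\gamma=h_{-t'}gh_t$ maps $\Lambda_x^L$ onto $\Lambda_y^L$. It satisfies $\|\gamma\|=O(1)$ and $\gamma_{12}=g_{12}$.

The matrix $\gamma$ is determined by the images of a reduced basis of $\Lambda_x^L$, and these have length $O(1/r)$. By (1), only $O(r^{-4})$ matrices $\gamma$ can occur as $n$ varies.

We also have $g_{21}=\gamma_{21}+t\gamma_{22}-t'\gamma_{11}-tt'\gamma_{12}$, and hence
$$\big|\gamma_{21}+(p\gamma_{22}-q\gamma_{11})s-pq\gamma_{12}s^2\big|\ll\theta.$$
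The leading coefficient of this quadratic has absolute value at least 1. So $s$ is within $O(\theta^{1/2})$ of one of its two complex roots. Each $\gamma$ therefore accounts for $O(L^2\theta^{1/2})$ values of $n$.

Averaging over $0\le n<L^2$ and using the invariance of $\lambda$, we obtain
$$\lambda(\mathcal E(L,\varepsilon))\ll r^2+r^{-4}\theta^{1/2}=2\theta^{1/6}.$$

**Step 2: summing over scales.** By Lemma 1(a), $\eta$ is $\nu$-almost surely injective on both lattices. On the event in the hypothesis, the rule $\eta(gv)=(q/p)\eta(v)$ then defines a group isomorphism $g:\Lambda_1\to\Lambda_2$. It extends to a linear map with second row $(0,q/p)$. Choose $C\ge4$ and $c>0$ so that such a map with $\|g\|<C$ exists with $\nu$-probability greater than $c$.

For $\varepsilon>0$, consider the pairs of lattices related by some $g$ with
$$\|g\|<C,\qquad|g_{21}|<\varepsilon,\qquad|g_{22}-q/p|<\varepsilon.\tag{6}$$
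They form an open subset of $X^2$. So for large $L$ in our sequence, with $\lambda$-probability greater than $c$, some $g$ satisfying (6) maps $\Lambda_x^L$ onto $\Lambda_y^L$.

Suppose this $g$ has $g_{12}\ne0$, and let $l\ge0$ be the least integer with $4^l|g_{12}|\ge1$. Conjugation by $D_{2^l}$ multiplies $g_{12}$ by $4^l$, multiplies $g_{21}$ by $4^{-l}$, and fixes the diagonal. Hence $(x,y)\in\mathcal E(2^lL,4^{-l}\varepsilon)$. By (5),
$$\sum_{l\ge0}\lambda\big(\mathcal E(2^lL,4^{-l}\varepsilon)\big)\ll\varepsilon^{1/6}+L^{-1/12}.$$
The sum is less than $c/2$ when $\varepsilon$ is small and $L$ is large. So $g_{12}=0$ with positive probability.

Conjugating by $D_L^{-1}$, we conclude that for every small $\varepsilon$ the set
$$Y_\varepsilon=\{(x,y):g\Lambda_x=\Lambda_y\text{ for some lower triangular }g\text{ with }|g_{22}-q/p|<\varepsilon\}$$
has positive $\lambda$-measure.

**Step 3: the triangular case.** A lower triangular automorphism of $\Lambda_x$ corresponds to a matrix in $GL_2(\mathbb Z)$ with eigenvector $(-b,a)$. For almost every $x$ the ratio $b/a$ is transcendental, and the automorphism must then be $\pm I$. So almost surely there is at most one lower triangular $g=g(x,y)$ with $g\Lambda_x=\Lambda_y$ and $g_{22}>0$. Where it exists,
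$$g(T^{pn}x,T^{qn}y)=h_{R_{qn}(y)}\,g(x,y)\,h_{-R_{pn}(x)}.\tag{7}$$
The diagonal entries do not change in (7), so $Y_\varepsilon$ is invariant. By ergodicity it has full measure. Letting $\varepsilon\to0$ gives $g_{22}=q/p$ almost surely.

The lower left entry of (7) is
$$g_{21}+g_{22}R_{pn}(x)-g_{11}R_{qn}(y)=\tau nq(1-g_{11})+o(n).$$
By Poincaré recurrence, its absolute value almost surely does not tend to infinity. Hence $g_{11}=1$. Both lattices are unimodular, so $|\det g|=1$, which gives $p=q$.

Thus $\Lambda_y=h_s\Lambda_x$ for some $s$. As $\Lambda_y$ has a primitive horizontal vector of length at most 1, we have $s=R_k(x)$ for some $k$. So $y=T^kx$ by (F1). The graph of each $T^k$ is invariant, and by ergodicity one of these graphs has full measure. ∎

## 6. Proof of Theorem A

We induct on $d$, the case $d=1$ being trivial. If some coordinate is free, it forms an independent block, and we apply the inductive hypothesis to the others. So assume there is no free coordinate, and apply Proposition 4.

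If $d=2$, then $J_1=J_2$ and this set is infinite. Its differences generate both $p_1^{-1}\eta(\Lambda_1)$ and $p_2^{-1}\eta(\Lambda_2)$. These groups therefore coincide with positive $\nu$-probability, and Proposition 5 finishes this case.

Let $d\ge3$. By the case $d=2$, any two coordinates are either independent, or have the same exponent and differ by a fixed power of $T$. If the latter holds for some pair, delete one of the two coordinates and use induction.

Otherwise the coordinates are pairwise independent. Then the lattices $\Lambda_i$ are pairwise independent under $\nu$, and their laws are absolutely continuous by Lemma 1(a). For each fixed $t\ne0$, the set $\{\Lambda:t\in\eta(\Lambda)\}$ is $m_X$-null. The groups $\eta(\Lambda_i)$ are countable, so Fubini's theorem gives
$$p_i^{-1}\eta(\Lambda_i)\cap p_l^{-1}\eta(\Lambda_l)=\{0\}\qquad(i\ne l)$$
almost surely. Assertion 1 of Proposition 4 now gives $\#(J_i\cap J_l)\le1$. Assertion 3 then gives $\#J_i\le d-1$ for every $i$. This contradicts assertion 2. ∎

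## 7. Proof of Corollary B

Let $\Delta_k$ be the law of $(x,T^kx)$. By Theorem A, every two-fold self-joining of $T$ is a convex combination
$$c\,(m\otimes m)+\sum_{k\in\mathbb Z}c_k\Delta_k.\tag{8}$$

**Centralizer and factors.** These deductions are standard [Ru]. The graph of a measure-preserving map commuting with $T$ carries an ergodic joining other than $m\otimes m$. So the map is a power of $T$. A root of $T$ commutes with $T$, and $T$ is aperiodic, so there are no roots of order at least 2.

If $\pi$ is a factor map, the relatively independent joining over it has the form (8) and is carried by $\{\pi x=\pi y\}$. If $c>0$, then $\pi$ is constant. If $c_k>0$ for some $k\ne0$, then $\pi=\pi\circ T^k$, so $\pi$ is constant by (F3). Otherwise the joining is $\Delta_0$, and $\pi$ is an isomorphism.

**Mixing of all orders.** We use the theorem of [ABB] that $m(A\cap T^{-n}B)\to m(A)m(B)$ for all Borel sets $A,B$. This is the only place where it is needed.

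Let $\lambda$ be any weak limit on $\overline\Omega^d$ of the laws of $(T^{n_1}x,\dots,T^{n_d}x)$, where $|n_i-n_l|\to\infty$ for all $i\ne l$. Its marginals are $m$. Since $T$ is continuous $m$-almost everywhere, $\lambda$ is a self-joining of $T$.

By [ABB], its coordinates are pairwise independent. It therefore gives zero mass to each set $\{x_l=T^kx_i\}$ with $i\ne l$. By Theorem A, almost all its ergodic components equal $m^{\otimes d}$, so $\lambda=m^{\otimes d}$. Hence
$$\int\prod_if_i(T^{n_i}x)\,dm\to\prod_i\int f_i\,dm$$
for continuous $f_i$. Approximation in $L^1(m)$ extends this to bounded measurable $f_i$. ∎

## 8. Proof of Corollary C

In both cases of the corollary,
$$\frac1N\sum_{n\le N}\delta_{T^nx}\to m.\tag{9}$$
For Farey sequences this is [AC, Theorem 1.3]. If $b/a$ is irrational, then $\Lambda_x$ has no nonzero vertical vector, so its horocycle orbit is not periodic. By Dani and Smillie [DS], every such orbit is equidistributed for $m_X$. Apply this to the function equal to $f(y)$ at $h_s\Lambda_y$, for $y\in\Omega$ and $0\le s<1$, and to zero elsewhere. This function is bounded and continuous $m_X$-almost everywhere. Dividing by the result for $f=1$ gives (9).

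Let $\lambda$ be a weak limit of the empirical measures of $(T^{p_1n}x,\dots,T^{p_dn}x)$, $n\le N/p_d$. By (9), its marginals are at most $p_d\,m$. So $T^{p_1}\times\dots\times T^{p_d}$ is continuous $\lambda$-almost everywhere, and it preserves $\lambda$. By (F3) the marginals equal $m$. As the $p_i$ are distinct, Theorem A gives $\lambda=m^{\otimes d}$. This proves the first limit.

For the second limit we use the argument of Kátai [K] and Bourgain–Sarnak–Ziegler [BSZ]. By the prime number theorem, we may assume that $\int f\,dm=0$ and $|f|\le1$. Put $y_n=f(T^nx)$. Take a finite set $\mathcal P$ of primes with $H=\sum_{p\in\mathcal P}1/p\ge1$, and let $\omega(n)$ count the primes of $\mathcal P$ dividing $n$. Expanding the square gives
$$\sum_{n\le N}(\omega(n)-H)^2\le NH+O_{\mathcal P}(1).$$
Also, $\mu(pn)=-\mu(n)$ unless $p\mid n$. So for large $N$,
$$\sum_{n\le N}\mu(n)y_n=-\frac1H\sum_{n\le N}\mu(n)\sum_{p\in\mathcal P,\ p\le N/n}y_{pn}+O(NH^{-1/2}).$$
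By Cauchy–Schwarz and the first limit, the squared modulus of the double sum is at most
$$N\sum_{p,q\in\mathcal P}\Big|\sum_{n\le N/\max(p,q)}y_{pn}\overline{y_{qn}}\Big|\le N^2(H+o(1)).$$
Thus $\limsup N^{-1}\big|\sum_{n\le N}\mu(n)y_n\big|\ll H^{-1/2}$, and $H$ can be arbitrarily large.

Finally, if $b/a$ is rational, then $x$ is periodic [AC, Theorem 1.4]. The second limit then follows from the prime number theorem in arithmetic progressions. ∎

**Remark.** Lemma 2 uses the additive structure of $\mathbb Z^2$. The corresponding joining problem for non-arithmetic packings, such as the Apollonian-9 packing in [RZ], is not settled here.
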